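\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hook}{\lrcorner\,}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title{An $h$-principle for harmonic quaternionic structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\sloppy

\begin{abstract}
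We prove that every $\Sp(2)\Sp(1)$-structure on a closed connected $8$-manifold is homotopic to one whose fundamental $4$-form is closed and represents any prescribed cohomology class of positive square. The existence of harmonic quaternionic structures in dimension eight is therefore a purely topological question. The structures we obtain are smooth and can be taken to be non-Einstein. They exist on all three Wolf spaces, and on manifolds with any finitely presented fundamental group.
\end{abstract}

Several of the holonomy groups in Berger's list are stabilizers of a single exterior form. Requiring this form to be closed, rather than parallel, often defines a geometry with torsion. The local theory of these geometries is well understood. Conti \cite{Conti} showed that the corresponding exterior differential system is involutive when the form restricts to a stable form on some hyperplane, and that real analytic data on a submanifold then extend to a neighbourhood; for the related Cauchy problem for parallel spinors, see \cite{AMM}. Such results produce germs. They do not say which closed manifolds carry the geometry.

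One of the systems considered in \cite{Conti} belongs to the quaternionic $4$-form, whose stabilizer in dimension $4n$ is $\Sp(n)\Sp(1)$. Swann \cite{Swann} proved that for $n\geq3$ this form is parallel as soon as it is closed. Dimension eight is exceptional, and Salamon \cite{Salamon:Almost} found a compact $8$-manifold on which the form is closed but not parallel; structures with closed form are called \emph{harmonic}. Further examples on nilmanifolds were given by Giovannini \cite{Giovannini} and by Conti and Madsen \cite{ContiMadsen}. Conti, Madsen and Salamon \cite{CMS} then obtained simply connected examples by deforming the Wolf space $\Gtwo/\mathrm{SO}(4)$. All these constructions rely on symmetry. To our knowledge no general existence theorem was available, and no non-parallel example was known on $\mathbb{HP}^2$.

\smallskip
Existence theorems on closed manifolds are known for some forms with an open $\GL$-orbit. Crowley and Nordstr\"om \cite{CrowleyNordstrom} proved an $h$-principle for coclosed $\Gtwo$-structures, and Mayther \cite{Mayther} extended it to several other closed stable forms. These results apply Gromov's convex integration \cite{Gromov} to an open, ample relation. The quaternionic form fails both requirements. Its orbit has codimension $19$, and in each principal direction the orbit lies in a proper convex cone. Convexity of this kind is also present for closed $\Gtwo$-structures, whose existence on $S^7$ is listed as an open problem in \cite{FinoFowdar}.

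In this paper we solve the existence problem for harmonic $\Sp(2)\Sp(1)$-structures on closed manifolds: the obvious necessary conditions are sufficient (Theorem~\ref{thm:main}). We find a path of $4$-forms along which the convexity is lost after two changes of direction (Lemma~\ref{lemma:path}). Three corrugations then yield closed forms arbitrarily near the quaternionic orbit (Theorem~\ref{thm:approximate}). Finally, we show that a closed form which is uniformly near the orbit is cohomologous to a smooth harmonic structure, with no hypothesis on its derivatives (Theorem~\ref{thm:perturbation}). The corrugations go back to Nash \cite{Nash} and Gromov. In the last step we avoid a loss of derivatives by inserting an elliptic operator, an idea used by G\"unther \cite{Gunther} for isometric embeddings; the ellipticity comes from the hyperplane stability exploited in \cite{Conti}.

\section{Harmonic $\Sp(2)\Sp(1)$-structures}
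\label{sec:statement}
In this section we fix our conventions and state the results.

Identify $\R^8$ with $\C^4$, with coordinates $z_j=x_j+iy_j$, $0\leq j\leq 3$, and set
\[\omega_j=dx_j\wedge dy_j,\qquad \Upsilon=dz_0\wedge dz_1\wedge dz_2\wedge dz_3.\]
We often omit the wedge sign. The forms
\[\omega_I=\omega_0+\omega_1-\omega_2-\omega_3,\qquad \omega_J+i\omega_K=dz_0dz_1+d\bar z_2d\bar z_3\]
are a hyperk\"ahler triple for the Euclidean metric, and the quaternionic form is
\begin{equation}
\label{eqn:Omega}
\Omega_0=\tfrac12(\omega_I^2+\omega_J^2+\omega_K^2)=\re\Upsilon+3\omega_0\omega_1+3\omega_2\omega_3-(\omega_0+\omega_1)(\omega_2+\omega_3).
\end{equation}
Its stabilizer in $\GL(8,\R)$ is $G=\Sp(2)\Sp(1)$, which acts transitively on the unit sphere \cite{Salamon:Book}. We identify a $G$-structure on an $8$-manifold with the $4$-form $\Omega$ that is pointwise modelled on $\Omega_0$. It determines a metric and an orientation, for which $\Omega$ is self-dual and $\Omega^2>0$. The structure is \emph{harmonic} if $d\Omega=0$.

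\begin{theorem}
\label{thm:main}
Let $M$ be a closed connected $8$-manifold with a $G$-structure $\Omega$, oriented by $\Omega^2$, and let $a\in H^4(M;\R)$. Then $\Omega$ is homotopic through $G$-structures to a smooth harmonic structure with cohomology class $a$ if and only if $\int_Ma^2>0$. The harmonic structure can be chosen so that its metric is not Einstein; in particular, it is then not parallel.
\end{theorem}

\begin{corollary}
\label{cor:criterion}
A closed connected oriented $8$-manifold has a harmonic $G$-structure inducing its orientation if and only if it has some $G$-structure inducing its orientation and $b_4^+>0$. Each of the Wolf spaces $\mathbb{HP}^2$, $\mathrm{Gr}_2(\C^4)$ and $\Gtwo/\mathrm{SO}(4)$ has a non-parallel harmonic $G$-structure.
\end{corollary}

The existence of a $G$-structure is a problem in obstruction theory, studied in \cite{CadekVanzura}. We also obtain the following.

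\begin{corollary}
\label{cor:examples}
Every finitely presented group is the fundamental group of a closed $8$-manifold with a harmonic $G$-structure. Every closed connected spin $7$-manifold is diffeomorphic to a hypersurface in a closed $8$-manifold with a harmonic $G$-structure.
\end{corollary}

The proofs are completed in Section~\ref{sec:proofs}.

\section{Four-forms and hyperplanes}
\label{sec:algebra}
In this section we collect the linear algebra. We write $\Lambda^p$ for $\Lambda^p(\R^8)^*$, and $A\cdot\Pi$ for the derivative of $\exp(\tau A)^*\Pi$ at $\tau=0$. A form is \emph{stable} if its orbit under the general linear group is open \cite{Hitchin}.

Given $\Pi\in\Lambda^4$ and a covector $\xi\neq0$, the \emph{slice} $\Pi+\xi\wedge\Lambda^3$ consists of the forms with the same restriction to $\ker\xi$ as $\Pi$. The square of a form is an affine function on the slice; we call the set where it is positive the \emph{positive half}. Let $H(\Pi,\xi)$ be the identity component of the group of linear automorphisms that preserve $\ker\xi$ and the restriction of $\Pi$ to it. This group acts on the slice.

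For real numbers $m_{jk}=m_{kj}$, put $\Omega[m]=\re\Upsilon+\sum_{j<k}m_{jk}\,\omega_j\omega_k$. Then
\begin{equation}
\label{eqn:square}
\Omega[m]^2=2(4+m_{01}m_{23}+m_{02}m_{13}+m_{03}m_{12})\,\omega_0\omega_1\omega_2\omega_3.
\end{equation}

\begin{lemma}
\label{lemma:slice}
Let $\{j,k,l,n\}=\{0,1,2,3\}$, and assume $m_{kl}m_{ln}<0$ and $m_{kn}m_{ln}<0$.
\begin{enumerate}
\item[(i)] The restriction $\psi$ of $\Omega[m]$ to $\ker dx_j$ is stable, and every $6$-form on $\ker dx_j$ is divisible by $\psi$.
\item[(ii)] Suppose also that $\Omega[m]^2>0$ and that $m_{jk}m_{ln}$ lies strictly between $m_{jl}m_{kn}$ and $m_{jn}m_{kl}$. Then the convex hull of the orbit of $\Omega[m]$ under $H(\Omega[m],dx_j)$ is the positive half of the slice.
\end{enumerate}
\end{lemma}
\begin{proof}
We may permute the complex coordinates, rescale them by positive factors with product one, and replace $\Omega[m]$ by $-\Omega[m]$. A change in the sign of $\Upsilon$ is undone by $z_0\mapsto-z_0$. Thus we may assume $(j,k,l,n)=(0,1,2,3)$, $m_{23}=1$ and $m_{12}=m_{13}=-1$. Set
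\[p_1=m_{01}m_{23},\quad p_2=m_{02}m_{13},\quad p_3=m_{03}m_{12},\]
and let $\Upsilon'=dz_1dz_2dz_3$, $\omega'=\omega_1-\omega_2-\omega_3$. Then $\Omega[m]=\psi+dx_0\wedge\beta$, with
\[\psi=\tfrac12\omega'^2-dy_0\wedge\im\Upsilon',\qquad \beta=\re\Upsilon'+dy_0\wedge(p_1\omega_1-p_2\omega_2-p_3\omega_3).\]
The form $\psi$ is the Hodge dual of $\varphi=\re\Upsilon'+dy_0\wedge\omega'$. This is the standard $3$-form of the split group $\Gtwo^*$, with metric
\[b=dy_0^2+|dz_1|^2-|dz_2|^2-|dz_3|^2.\]
Statement (i) is a standard property of $\psi$. We also use the following standard facts (see \cite{Bryant}). The identity component of the stabilizer of $\psi$ is $\Gtwo^*$, and it acts transitively on null lines. The space of $3$-forms is the direct sum of $\{X\hook\psi\}$ and $\{h\cdot\varphi\}$, where $X$ is a vector and $h$ a $b$-symmetric endomorphism. The map $h\mapsto h\cdot\varphi$ is injective, and the traceless $h$ form an irreducible module.

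The orbit in (ii) consists of the forms $\psi+dx_0\wedge(r\,g^*\beta+X\hook\psi)$, with $r>0$ and $g\in\Gtwo^*$. We have $\beta=h\cdot\varphi$, where $h$ has eigenvalue $h_0$ on $\partial_{y_0}$ and $h_i$ on the $z_i$-plane, and
\[h_1+h_2+h_3=1,\qquad h_0+2h_i=p_i\quad(i=1,2,3).\]
On the null vector $\partial_{x_1}+\partial_{x_i}$, $i=2,3$, the quadratic form $\kappa=b(h\cdot,\cdot)$ takes the value $\frac12(p_1-p_i)$. By hypothesis, $\kappa$ therefore takes both signs on null vectors.

Let $\ell$ be a linear functional on $3$-forms that is bounded below on the orbit. Then $\ell$ vanishes on each $X\hook\psi$. Viewed as a functional on quadratic forms, it satisfies $\ell(g^*\kappa)\geq0$ for all $g\in\Gtwo^*$. Take a regular one-parameter subgroup $a_s$ of a split Cartan subgroup. Its extreme weight spaces are spanned by null vectors $n_\pm$, which we normalize to have weights $\pm1$ and $b(n_+,n_-)=1$. As $s\to\infty$,
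\[e^{-2s}a_s^*\kappa\longrightarrow\kappa(n_+)\,b(n_-,\cdot)^2.\]
Multiplying $a_s$ on either side by elements of $\Gtwo^*$, we find $\kappa(n)\,\ell\bigl(b(n',\cdot)^2\bigr)\geq0$ for all null vectors $n$ and $n'$. Hence $\ell$ vanishes on the squares $b(n',\cdot)^2$, which span the traceless quadratic forms. So $\ell$ is a multiple of $\beta'\mapsto\beta'\wedge\psi$. It follows that the closed convex hull of the orbit is the closure of the positive half, which gives (ii).
\end{proof}

Part (i) applies to $\Omega_0$ with $(j,k)=(0,1)$. By transitivity, $\Omega_0$ restricts to a stable form on every hyperplane. Part (ii) does not apply: for $\Omega_0$ the form $\kappa$ is positive definite, so the convex hull is a proper cone. To get around this, set $v=\omega_0\wedge(\omega_1+3\omega_3)$ and
\[\Pi_s=\begin{cases}\Omega_0+\frac23s\,v,&0\leq s\leq1,\\[2pt] \Pi_1-\frac{11}3(s-1)\,\omega_0\omega_1,&1\leq s\leq2.\end{cases}\]
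All these forms lie in the slice $\Omega_0+dx_0\wedge\Lambda^3$. Let $B_\tau=\exp(\tau A)$ be the one-parameter group that fixes $z_0$ and $z_2$ and acts by
\[(z_1,\sqrt3z_3)\longmapsto(z_1\cosh\tau+\sqrt3z_3\sinh\tau,\ z_1\sinh\tau+\sqrt3z_3\cosh\tau).\]

\begin{lemma}
\label{lemma:path}
\begin{enumerate}
\item[(i)] The group $B_\tau$ lies in $H(\Omega_0,dx_0)$. If $0\leq s\leq1$ and $\cosh2\tau=1+s/2$, then $\Pi_s=\frac12(B_\tau^*\Omega_0+B_{-\tau}^*\Omega_0)$.
\item[(ii)] $\Pi_2$ lies in the convex hull of the orbit of $\Pi_1$ under $H(\Pi_1,dx_1)$.
\item[(iii)] The convex hull of the orbit of $\Pi_2$ under $H(\Omega_0,dx_0)$ is the positive half of $\Omega_0+dx_0\wedge\Lambda^3$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $B_\tau$ preserves $\Upsilon$, $\omega_1\omega_3$ and $\omega_1-3\omega_3$. Since
\begin{align*}
\Omega_0={}&\re\Upsilon-\omega_1\omega_3-\omega_2(\omega_1-3\omega_3)-\omega_0\omega_2\\
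&+\tfrac53\omega_0(\omega_1-3\omega_3)+\tfrac43v,
\end{align*}
we obtain
\begin{equation}
\label{eqn:boost}
B_\tau^*\Omega_0=\Omega_0+\tfrac43(\cosh2\tau-1)\,v+\sinh(2\tau)\,v'
\end{equation}
for a fixed $v'\in\omega_0\wedge\Lambda^2$. This proves (i).

The forms $\Pi_1$ and $\Pi_2$ are of the type $\Omega[m]$, with
\[m_{23}=3,\quad m_{03}=1,\quad m_{02}=m_{12}=m_{13}=-1,\]
and $m_{01}$ equal to $\frac{11}3$ and $0$ respectively. The three products in \eqref{eqn:square} are $(11,1,-1)$ for $\Pi_1$ and $(0,1,-1)$ for $\Pi_2$, so both squares are positive. Lemma~\ref{lemma:slice}(ii) applies to $\Pi_1$ with $(j,k)=(1,3)$, because $1$ lies between $11$ and $-1$. As $\Pi_2-\Pi_1$ is divisible by $dx_1$, we get (ii). The same lemma applies to $\Pi_2$ with $(j,k)=(0,1)$, because $0$ lies between $1$ and $-1$. This gives (iii).
\end{proof}

We now turn to the infinitesimal picture. Write $\Lambda^4=\cT\oplus\cN$, where $\cT=\mathfrak{gl}(8,\R)\cdot\Omega_0$ and $\cN$ is its orthogonal complement, and accordingly $w=w^\top+w^\perp$. Near $\Omega_0$, the orbit consists of the points $\Omega_0+w$ with $w^\perp=f(w^\top)$, where $f$ is smooth, $G$-equivariant and vanishes to second order at zero. Its defining function has the form
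\begin{equation}
\label{eqn:F}
F(w)=w^\perp-f(w^\top)=w^\perp-Q(w,w)+O(|w|^3),
\end{equation}
with $Q$ a symmetric bilinear map with values in $\cN$.

\begin{lemma}
\label{lemma:normal}
\begin{enumerate}
\item[(i)] For each $\xi\neq0$, the map $b\mapsto(\xi\wedge b)^\perp$ from $\Lambda^3$ to $\cN$ is onto.
\item[(ii)] There are unit covectors $\xi_1,\dots,\xi_m$ and forms $w_j\in\cT\cap(\xi_j\wedge\Lambda^3)$ such that the vectors $Q(w_j,w_j)$ span $\cN$ and add up to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
Stability on $\ker\xi$ gives $\Lambda^4=\cT+\xi\wedge\Lambda^3$, which is (i).

For (ii), we use the decomposition into inequivalent irreducible $G$-modules \cite{Salamon:Book,Swann}
\[\Lambda^4_+=\R\oplus S^4H\oplus(\Lambda^2_0E\otimes S^2H)\oplus V,\qquad \Lambda^4_-=\Lambda^2_0E\oplus(S^2E\otimes S^2H).\]
Here $E$ and $H$ are the standard modules of $\Sp(2)$ and $\Sp(1)$, and $V$ is a $14$-dimensional module on which $\Sp(1)$ acts trivially. Comparison with $\cT\cong\mathfrak{gl}(8,\R)/\mathfrak{g}$ shows that $\cN=S^4H\oplus V$.

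By \eqref{eqn:boost}, the form $w=A\cdot\Omega_0$ is divisible by $dx_0$ and satisfies $Q(w,w)=\frac83v^\perp$. The form $\frac12\omega_I^2$ lies in $\R\oplus S^4H$. The form $\omega_0\omega_1+\omega_2\omega_3$ is self-dual and $\Sp(1)$-invariant, so it lies in $\R\oplus V$. We compute
\[\langle v,\Omega_0\rangle=0,\qquad\langle v,\tfrac12\omega_I^2\rangle=-2,\qquad\langle v,\omega_0\omega_1+\omega_2\omega_3\rangle=1.\]
Thus both components of $Q(w,w)$ are non-zero, and its $G$-orbit spans $\cN$. The orbit has barycentre zero, so zero is an interior point of its convex hull. The same is then true of a finite subset of the orbit. Rescaling the corresponding translates of $w$ gives (ii).
\end{proof}

\section{Corrugations along a hyperplane field}
\label{sec:corrugation}
In this section we adapt the basic step of convex integration to our needs. The hyperplane fields that occur below are only continuous, and in general not integrable. From now on $M$ is a closed $8$-manifold.

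\begin{lemma}
\label{lemma:corrugation}
Let $U\subset M$ be open, let $\xi$ be a continuous nowhere vanishing $1$-form on $\overline U$, and let $J\ni0$ be a compact interval. Let $w(x,\tau)$, $(x,\tau)\in\overline U\times J$, be a continuous family of $4$-forms such that $w(x,\tau)-w(x,0)$ is divisible by $\xi$. Let $\nu_x$ be a weakly continuous family of probability measures on $J$, equal to the Dirac mass $\delta_0$ for $x\in\partial U$. Set $\overline w(x)=\int w(x,\cdot)\,d\nu_x$.

Then for every $\delta>0$ there are a continuous function $\tau\colon U\to J$ and a smooth $3$-form $\eta$, both compactly supported in $U$, such that
\[|\eta|<\delta,\qquad\bigl|d\eta(x)-w(x,\tau(x))+\overline w(x)\bigr|<\delta.\]
\end{lemma}
\begin{proof}
The quantile function of $\nu_x$ depends continuously on $x$ as an element of $L^1(\R/\Z)$. Smoothing it, and cutting off near $\partial U$, we obtain a continuous compactly supported map $T\colon U\times\R/\Z\to J$ such that the mean of $w(x,T(x,\cdot))$ is $\delta$-close to $\overline w(x)$. We may replace $\overline w$ by this mean. Then
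\[\gamma(x,\theta)=w(x,T(x,\theta))-\overline w(x)\]
has compact support, has mean zero in $\theta$, and is divisible by $\xi$.

Cover the support by open sets $U_1,\dots,U_k\subset U$, at most nine of which meet at any point. We take them so small that $U_i$ carries a smooth function $\phi_i$ with $d\phi_i$ within an angle $\delta$ of $\xi$. Choose continuous functions $\chi_i$, compactly supported in $U_i$, such that at each point of the support of $\gamma$ at least one of them equals $1$. Let $Z(t)=2\operatorname{dist}(t,\Z)$, and put
\[\Gamma(x,t_1,\dots,t_k)=\gamma\Bigl(x,\sum_i\chi_i(x)Z(t_i)\Bigr).\]
Let $\Gamma_i$ be the average of $\Gamma$ over $t_{i+1},\dots,t_k\in\R/\Z$. Since $Z$ is uniformly distributed on $[0,1]$, we have $\Gamma_0=0$.

We now substitute $t_i=\lambda_i\phi_i(x)$, one index at a time. Suppose that $\lambda_1,\dots,\lambda_{i-1}$ have been chosen. Then $\Gamma_i-\Gamma_{i-1}$ is a loop in $t_i$ with mean zero. It is compactly supported in $U_i$, divisible by $\xi$, and bounded by $2\sup|\gamma|$. Hence it is within $O(\delta)$ of $d\phi_i\wedge\partial_tb_i(x,t_i)$, for some smooth periodic family of $3$-forms $b_i$ compactly supported in $U_i$. The form $\eta_i=\lambda_i^{-1}b_i(x,\lambda_i\phi_i)$ satisfies
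\[\eta_i=O(\lambda_i^{-1}),\qquad d\eta_i=d\phi_i\wedge\partial_tb_i+O(\lambda_i^{-1}),\]
and we choose $\lambda_i$ so large that both error terms are smaller than $\delta$.

Set $\eta=\sum\eta_i$ and $\tau(x)=T\bigl(x,\sum\chi_iZ(\lambda_i\phi_i)\bigr)$. At most nine errors add up at each point, so the estimates hold with $O(\delta)$ in place of $\delta$. As $\delta$ is arbitrary, this suffices.
\end{proof}

We shall also use two standard results from the theory of the $h$-principle.

\smallskip
\emph{Approximation by closed forms} \cite[\S4.7]{EliashbergMishachev}. Let $K\subset M$ be a polyhedron of positive codimension, $\Omega$ a $p$-form and $a\in H^p(M;\R)$. For every $\eps>0$ there are a diffeomorphism $h$ isotopic to the identity and a closed form in the class $a$ which is $\eps$-close to $\Omega$ on a neighbourhood of $h(K)$.

\smallskip
\emph{The loop lemma} \cite[\S2.4.1]{Gromov}, \cite[Ch.~2]{Spring}. Let $\mathcal R$ be an open subset of an affine bundle over a cube, and let $\sigma$, $\sigma'$ be continuous sections that agree near the boundary. Assume that $\sigma$ takes values in $\mathcal R$, and that $\sigma'(x)$ lies in the convex hull of the component of $\mathcal R_x$ containing $\sigma(x)$. Then there is a continuous family of loops in the fibres of $\mathcal R$, based at $\sigma$, with mean $\sigma'$, which are constant near the boundary.

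\section{Closed forms near the quaternionic orbit}
\label{sec:approximate}
In this section we prove an approximate version of Theorem~\ref{thm:main}. We assume that $M$ is connected, that $\Omega$ is a $G$-structure on $M$, and that $\int_Ma^2>0$. A difference $\Phi-\Omega'$, with $\Omega'$ a $G$-structure, is always measured in the metric of $\Omega'$.

We first confine the problem to one direction in one cube.

\begin{proposition}
\label{prop:cube}
For every $\eps>0$ there are a smooth closed form $\Phi$ in the class $a$, a continuous $G$-structure $\Omega'$ homotopic to $\Omega$, and an embedded cube $C=D\times I\subset M$, with coordinate $t$ on the interval $I$, such that:
\begin{enumerate}
\item[(i)] $|\Phi-\Omega'|<\eps$ on a neighbourhood of $M\setminus\inte C$;
\item[(ii)] on $C$, the form $\Phi-\Omega'$ is divisible by $dt$, and $\Phi^2>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
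\emph{Step 1: the cube.} Triangulate $M$, and remove from the $7$-skeleton the open simplices dual to a maximal tree in the dual graph. The result is a polyhedron $K$ of measure zero whose complement is diffeomorphic to $\R^8$. After moving $K$, we have a closed form $\Phi$ in the class $a$ which is as close as we please to $\Omega$ near $K$.

Take oriented coordinates $t,q_1,\dots,q_7$ on $M\setminus K$. Choose coordinate cubes $C'=D'\times I'$ and $C=D\times I$, with $C'\subset\inte C$, so large that the approximation holds near $M\setminus\inte C'$ and $\int_{C'}\Phi^2>0$. In particular, $\Phi^2>0$ near $M\setminus\inte C'$.

Let $r$ denote restriction to the level sets of $t$. Since $G$ is transitive on the sphere, $r$ maps the positively oriented quaternionic forms onto a single $\GL_+(7,\R)$-orbit $\cS$. This orbit is open by Lemma~\ref{lemma:slice}(i), and the map is a fibre bundle by equivariance. We can therefore alter $\Omega$, by an amount comparable to $|\Phi-\Omega|$, so that $r(\Omega)=r(\Phi)$ near $C\setminus\inte C'$.

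It now suffices to add to $\Phi$ the differential of a form compactly supported in $\inte C$, in such a way that $\Phi^2>0$ and $r(\Phi)$ becomes a section of $\cS$ homotopic to $r(\Omega)$ relative to a neighbourhood of $\partial C$. Lifting the homotopy then gives $\Omega'$.

\emph{Step 2: distributing the volume.} Let $V(t)$ be the integral of $\Phi^2$ over the part of $C$ below level $t$. By Stokes' theorem, adding $d\zeta$ to $\Phi$, with $\zeta$ compactly supported in $\inte C$, changes $V(t)$ by
\begin{equation}
\label{eqn:helicity}
\int_{D\times\{t\}}\zeta\wedge(2\Phi+d\zeta).
\end{equation}
The function $V$ has positive derivative outside a compact subset of $\inte I'$, and its total increment over $I'$ is positive. So there is a smooth function $V_*$ with $V_*'>0$ such that $V-V_*$ is compactly supported in $\inte I'$. We shall arrange that $V=V_*$.

Small discrepancies are easily removed. Fix a ball $B\subset\inte D\setminus D'$. On $B\times I$ the form $r(\Phi)$ is stable, hence non-zero. So there is a $3$-form $\zeta_0$, supported in $B\times I$, with $\int_{D\times\{t\}}\zeta_0\wedge\Phi>0$ for all $t$. Apply \eqref{eqn:helicity} to $\zeta=s(t)\zeta_0$ and solve a quadratic equation for $s(t)$. We find a number $c_0>0$ such that any smooth change of $V$, compactly supported in $\inte I'$ and uniformly smaller than $c_0$, is realized in this way, with $r(\Phi)$ moving inside $\cS$. The number $c_0$ depends only on $\Phi|_{B\times I}$, which we leave untouched until Step 4.

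To make the discrepancy small, choose $\chi$ compactly supported in $\inte D'$ with $\int\chi^2=1$. Choose also $k(t)$, compactly supported in $\inte I'$ and equal to $1$ on the support of $V-V_*$. Put
\[\zeta=N^{-1/2}\chi\,\bigl((V-V_*)\cos(Nq_1)\,dq_2dq_3dq_4+k\sin(Nq_1)\,dq_5dq_6dq_7\bigr).\]
On each level set, $\zeta\wedge d\zeta=(V_*-V)\chi^2\,dq_1\dotsm dq_7$. Hence \eqref{eqn:helicity} equals $V_*-V+O(N^{-1/2})$. Adding $d\zeta$ with $N$ large, we may assume $|V-V_*|<c_0/2$.

\emph{Step 3: stability on the level sets.} We claim that, for each $i$, every component of the intersection of $\cS$ with a slice in the direction $dq_i$ has the whole slice as its convex hull. This kind of ampleness underlies \cite{CrowleyNordstrom,Mayther}, and the proof is short. Write an element of $\cS$ as $\psi_6+dq_i\wedge\rho$, with $\psi_6$ and $\rho$ forms on $\R^6$. The $4$-form $\psi_6$ is dual to a bivector. By the normal form of bivectors, it is invariant under the scalar action of $\mathrm{U}(1)$ for some complex structure on $\R^6$. This circle contains $-1$, which sends $\rho$ to $-\rho$. So the component of $\rho$ is an open cone which is symmetric about the origin, and the claim follows.

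Put $\Psi=r(\Omega)$, and write $r(\Phi)-\Psi=\sum_{i=1}^7dq_i\wedge E_i$, with the $E_i$ compactly supported in $\inte C'$. We remove the seven terms in turn. Suppose that only those with index at least $i$ remain. By the claim and the loop lemma, there are loops $w(x,\tau)$ in $\cS$, lying in the slice of $\Psi$ in the direction $dq_i$, based at $\Psi$, with mean $\Psi+dq_i\wedge E_i$, and constant near $\partial C'$. Apply Lemma~\ref{lemma:corrugation} on $\inte C'$, taking $\nu_x$ to be Lebesgue measure wherever the loop is not constant. Replace $\Phi$ by $\Phi+d\eta$ and $\Psi$ by
\[r(\Phi+d\eta)-\sum_{l>i}dq_l\wedge E_l.\]
The new $\Psi$ is $\delta$-close to $w(x,\tau(x))$. For small $\delta$ it is therefore a section of $\cS$, homotopic to the old one by a homotopy supported in $\inte C'$. Moreover $|\eta|<\delta$, while $d\eta$ is bounded independently of $\delta$. By \eqref{eqn:helicity}, the function $V$ changes by $O(\delta)$.

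After seven steps, $r(\Phi)$ is a section of $\cS$ in the required homotopy class, and $|V-V_*|<c_0$.

\emph{Step 4: positivity.} Use $\zeta_0$ to obtain $V=V_*$. Since $V'>0$, there is a positive $8$-form on $C$ which equals $\Phi^2$ near $\partial C$ and has the same function $V$. By the Poincar\'e lemma with compact supports and a parameter, it can be written as $\Phi^2+dt\wedge d\varkappa$, where $\varkappa$ is a family of $6$-forms on the level sets, compactly supported in $\inte C$. By Lemma~\ref{lemma:slice}(i), we can write $\varkappa=2\gamma\wedge r(\Phi)$, with $\gamma$ smooth and compactly supported. The form $\Phi+dt\wedge d\gamma$ has the same restriction to the level sets as $\Phi$. Its square is $\Phi^2+dt\wedge d\varkappa>0$.
\end{proof}

\begin{theorem}
\label{thm:approximate}
For every $\eps>0$ there are a smooth closed form $\Phi$ in the class $a$ and a smooth $G$-structure $\Omega'$, homotopic to $\Omega$, such that $|\Phi-\Omega'|<\eps$ on $M$.
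\end{theorem}
\begin{proof}
Start from Proposition~\ref{prop:cube}. As $C$ is contractible, there is a continuous coframe $e\colon TC\to\R^8$ such that $e^*\Omega_0=\Omega'$ and $e^*dx_0$ is a positive multiple of $dt$. We perform three corrugations. Each one adds an exact form to $\Phi$ and changes $e$ by a homotopy, both with compact support in $\inte C$. Norms on $C$ refer to the current coframe.

\emph{First corrugation.} The values of $(e^{-1})^*\Phi$ form a compact subset of the positive half of $\Omega_0+dx_0\wedge\Lambda^3$. By Lemma~\ref{lemma:path}(iii), this set lies in the convex hull of finitely many forms $g_i^*\Pi_2$, with $g_i\in H(\Omega_0,dx_0)$. Choose a path $(g_\tau,s_\tau)$, $0\leq\tau\leq1$, in $H(\Omega_0,dx_0)\times[0,2]$, which equals $(1,0)$ for $\tau\leq\frac12$ and passes through every $(g_i,2)$. Triangulating the convex hull, we obtain a weakly continuous family of probability measures $\nu'_x$ on $[\frac12,1]$ with
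\[\int e^*g_\tau^*\Pi_{s_\tau}\,d\nu'_x(\tau)=\Phi(x).\]
Let $\chi_1,\chi_2\colon C\to[0,1]$ be supported where $|\Phi-\Omega'|<\eps$, with $\chi_1=1$ near $\partial C$ and $\chi_2=1$ on the support of $\chi_1$. Set
\begin{gather*}
w(x,\tau)=e^*g_\tau^*\Pi_{s_\tau}+\chi_2\max(1-2\tau,0)\,(\Phi-\Omega'),\\
\nu_x=\chi_1\delta_0+(1-\chi_1)\nu'_x.
\end{gather*}
Then $\overline w=\Phi$. Apply Lemma~\ref{lemma:corrugation} on $\inte C$ with $\xi=dt$. Replace $\Phi$ by $\Phi+d\eta$ and $e$ by $g_{\tau(x)}e$, and put $s(x)=s_{\tau(x)}$. Scaling $\tau(x)$ to zero gives a homotopy between the two coframes. The second term of $w$ is present only where the coframe has not changed. So for small $\delta$ we have
\begin{equation}
\label{eqn:state}
|\Phi-e^*\Pi_s|<2\eps,
\end{equation}
where $s\colon C\to[0,2]$ is continuous and vanishes near $\partial C$.

\emph{Second corrugation.} By Lemma~\ref{lemma:path}(ii), we can fix once and for all a path $g'_\tau$, $0\leq\tau\leq1$, in $H(\Pi_1,dx_1)$ with $g'_0=1$, and a probability measure $\nu$, such that $\int(g'_\tau)^*\Pi_1\,d\nu=\Pi_2$. Apply Lemma~\ref{lemma:corrugation} with
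\begin{gather*}
U=\{s>1\},\qquad\xi=e^*dx_1,\\
w=e^*(g'_\tau)^*\Pi_1,\qquad\nu_x=(2-s)\delta_0+(s-1)\nu.
\end{gather*}
Here $\overline w=e^*\Pi_s$. Replace $\Phi$ by $\Phi+d\eta$, $e$ by $g'_{\tau(x)}e$ and $s$ by $\min(s,1)$. Then \eqref{eqn:state} holds again with $c\eps$ in place of $2\eps$, where $c$ depends only on the fixed path.

\emph{Third corrugation.} Let $\tau_s\geq0$ be defined by $\cosh2\tau_s=1+s/2$. Apply Lemma~\ref{lemma:corrugation} with
\begin{gather*}
U=\{s>0\},\qquad\xi=e^*dx_0,\\
w=e^*B_\tau^*\Omega_0,\qquad\nu_x=\tfrac12(\delta_{\tau_s}+\delta_{-\tau_s}),
\end{gather*}
where $\tau$ ranges over $[-\tau_1,\tau_1]$. By Lemma~\ref{lemma:path}(i), $\overline w=e^*\Pi_s$. Replacing $\Phi$ by $\Phi+d\eta$ and $e$ by $B_{\tau(x)}e$, we reach $|\Phi-e^*\Omega_0|<c'\eps$, with $c'$ an absolute constant.

The form $e^*\Omega_0$ extends by $\Omega'$ to a continuous $G$-structure on $M$, homotopic to $\Omega$. We approximate it by a smooth one. Since $\eps$ is arbitrary, the theorem follows.
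\end{proof}

\section{The perturbation theorem}
\label{sec:perturbation}
In this section we pass from approximate solutions to exact ones. The structures given by Theorem~\ref{thm:approximate} oscillate faster and faster as $\eps\to0$. We therefore need a smallness condition that does not involve their derivatives.

\begin{theorem}
\label{thm:perturbation}
There is an absolute constant $\eps>0$ with the following property. Let $\Omega$ be a smooth $G$-structure on a closed $8$-manifold, and let $\Phi$ be a smooth closed $4$-form with $|\Phi-\Omega|\leq\eps^3$. Then $\Phi$ is cohomologous to a smooth harmonic $G$-structure which is homotopic to $\Omega$ and whose metric is not Einstein.
\end{theorem}

The splitting $\cT\oplus\cN$ and the maps $F$ and $Q$ of \eqref{eqn:F} define corresponding objects on $M$. We have to solve
\begin{equation}
\label{eqn:main}
F(\Phi-\Omega+d\eta)=0
\end{equation}
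with $d\eta$ uniformly small. The linearization at $\Omega$ is underdetermined elliptic, which controls high frequencies, but we know nothing about its cokernel or the norm of an inverse. To deal with low frequencies we add small waves and modulate their amplitudes. The unknown will be a single section $u$ of $\cN$, which serves both purposes.

Fix a connection preserving the $G$-structure, and set $\sigma=1/12$. For a large parameter $\mu$, define
\[\|T\|_k=\sum_{i\leq k}\mu^{-i}\sup|\nabla^iT|+\mu^{-k-\sigma}[\nabla^kT]_\sigma,\]
where the H\"older seminorm is taken over pairs of points at distance at most $1/\mu$. For a fixed smooth tensor, $\|T\|_k\to\sup|T|$ as $\mu\to\infty$. Throughout the section, $c$ denotes absolute constants. The estimates are asserted for $\mu$ above a threshold, which may depend on $M$, $\Omega$, $\Phi$ and $\eps$.

\begin{lemma}
\label{lemma:resolvent}
The operator $Lu=u+\mu^{-2}(dd^*u)^\perp$ is an isomorphism from $C^{2,\sigma}(\cN)$ to $C^{0,\sigma}(\cN)$, and $\|u\|_2\leq c\|Lu\|_0$.
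\end{lemma}
\begin{proof}
The operator is self-adjoint and positive, and it is elliptic by Lemma~\ref{lemma:normal}(i). So it is invertible. Rescale the metric by $\mu^2$. As $\mu\to\infty$, the coefficients on balls of any fixed radius converge smoothly, uniformly in the centre, to those of the flat model $L_0u=u+(dd^*u)^\perp$ on $\R^8$. The interior Schauder estimates for elliptic systems \cite{Morrey} give
\[\|u\|_2\leq c\,(\|Lu\|_0+\sup|u|).\]
Suppose that $\sup|u|\leq c\|Lu\|_0$ holds for no absolute constant $c$. Then there are sections with $\sup|u|=1$ and $\|Lu\|_0\to0$, on a sequence of $G$-structures, with $\mu$ as large as we like for each. Centred at maximum points, a subsequence converges to a bounded non-zero solution of $L_0u=0$. But the full symbol of $L_0$ is at least the identity, so the Fourier transform shows that no such solution exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perturbation}]
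\emph{Step 1: the waves.} Take $\xi_j$ and $w_j$, $1\leq j\leq m$, as in Lemma~\ref{lemma:normal}(ii). Fix linear functionals $R_j$ on $\cN$ such that $\frac12\sum_jR_j(u)Q(w_j,w_j)=-u$.

Cover $M$ by finitely many small open sets $U_i$, which form nine families, each consisting of pairwise disjoint sets. Choose smooth functions $\chi_i$, compactly supported in $U_i$, with $\sum\chi_i^2=1$. Over each $U_i$ fix a frame of the $G$-structure, and use it to regard $\xi_j$, $w_j$ and $R_j$ as tensors on $U_i$.

If the sets are small enough, then for each index $\alpha=(i,j)$ there is a function $\phi_\alpha$ on $U_i$ such that $d\phi_\alpha$ is within an angle $\eps$ of $\xi_j$ and
\[3^n\leq|d\phi_\alpha|\leq2\cdot3^n.\]
Here $n\in\{1,\dots,9m\}$ numbers the pair consisting of $j$ and the family of $U_i$. Thus $|d\phi_\alpha\pm d\phi_\beta|\geq1$ on overlaps, for $\alpha\neq\beta$.

By Lemma~\ref{lemma:normal}(i), the space $\cT\cap(\xi\wedge\Lambda^3)$ depends smoothly on $\xi$. So there are smooth $3$-forms $b_\alpha$, compactly supported in $U_i$, with $|b_\alpha|\leq c$, such that
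\[w_\alpha:=d\phi_\alpha\wedge b_\alpha\in\cT,\qquad|w_\alpha-\chi_iw_j|\leq c\eps.\]
Write $R_\alpha$ for $R_j$ on $U_i$, and set $a_\alpha=(1+R_\alpha u)^{1/2}$. Then
\begin{equation}
\label{eqn:mean}
\tfrac12\sum_\alpha a_\alpha^2Q(w_\alpha,w_\alpha)=-u+S(u),
\end{equation}
where $S$ is a smooth affine bundle map with coefficients bounded by $c\eps$.

Let $\varkappa=(\alpha,\beta,\pm)$ range over all triples other than those of the form $(\alpha,\alpha,-)$. Put $\phi_\varkappa=\phi_\alpha\pm\phi_\beta$ and $a_\varkappa=a_\alpha a_\beta$. Again by Lemma~\ref{lemma:normal}(i), there are smooth $3$-forms $b_\varkappa$, compactly supported in the overlaps, with $|b_\varkappa|\leq c$ and
\[(d\phi_\varkappa\wedge b_\varkappa)^\perp=\tfrac12Q(w_\alpha,w_\beta).\]
The number of indices that are active at any point is bounded by an absolute constant. None of these choices depends on $\mu$.

\emph{Step 2: the equation.} Set $\lambda=\eps^{-2}\mu$ and
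\begin{equation}
\label{eqn:ansatz}
\eta(u)=\frac\eps\lambda\sum_\alpha a_\alpha\sin(\lambda\phi_\alpha)\,b_\alpha+\frac{\eps^2}\lambda\sum_\varkappa a_\varkappa\sin(\lambda\phi_\varkappa)\,b_\varkappa+\frac{\eps^2}{\mu^2}\,d^*u.
\end{equation}
We let $u$ range over a ball $\|u\|_2\leq r_0$, where $r_0$ is an absolute constant small enough to ensure $|R_\alpha u|\leq\frac12$. Then
\[\Phi-\Omega+d\eta(u)=\eps W+\eps^2W'+E,\]
where
\begin{align*}
W&=\sum_\alpha a_\alpha\cos(\lambda\phi_\alpha)\,w_\alpha,\\
W'&=\sum_\varkappa a_\varkappa\cos(\lambda\phi_\varkappa)\,d\phi_\varkappa\wedge b_\varkappa+\mu^{-2}dd^*u,\\
E&=\Phi-\Omega+\frac\eps\lambda\sum_\alpha\sin(\lambda\phi_\alpha)\,d(a_\alpha b_\alpha)+\frac{\eps^2}\lambda\sum_\varkappa\sin(\lambda\phi_\varkappa)\,d(a_\varkappa b_\varkappa).
\end{align*}
We have $W^\perp=0$. The oscillating terms of $Q(W,W)$ are cancelled by the choice of the $b_\varkappa$, and the remaining terms are given by \eqref{eqn:mean}. Hence
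\begin{equation}
\label{eqn:key}
(W')^\perp-Q(W,W)=Lu-S(u).
\end{equation}

The trigonometric factors have $\|\cdot\|_0$-norm at most $c(\lambda/\mu)^\sigma=c\eps^{-1/6}$. The forms $d(a_\alpha b_\alpha)$ and $d(a_\varkappa b_\varkappa)$ have $\|\cdot\|_0$-norm at most $c\mu$. Therefore
\[\|W\|_0+\|W'\|_0\leq c\eps^{-1/6},\qquad\|E\|_0\leq c\eps^{3-1/6}.\]
The same bounds hold for the Lipschitz constants of $W$, $W'$ and $E$ as functions of $u$, with respect to $\|\cdot\|_2$.

Now substitute in \eqref{eqn:F}. The term $E^\perp$ is $O(\eps^{3-1/6})$. The quadratic terms other than $\eps^2Q(W,W)$ are $O(\eps^{3-1/3})$, and the cubic remainder is $O(\eps^{3-1/2})$. By \eqref{eqn:key},
\[F(\Phi-\Omega+d\eta(u))=\eps^2\bigl(Lu-\mathcal E(u)\bigr),\]
where both $\|\mathcal E(u)\|_0$ and the Lipschitz constant of $\mathcal E$ are at most $c\eps^{1/2}$.

By Lemma~\ref{lemma:resolvent}, if $\eps$ is a sufficiently small absolute constant, then $L^{-1}\mathcal E$ is a contraction of the ball. Its fixed point $u$ solves \eqref{eqn:main}, and the linearization of the equation at $u$ is invertible.

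\emph{Step 3: regularity.} Second derivatives of $u$ enter the equation only through the term $\eps^2\mu^{-2}dd^*u$. The argument $w$ of $F$ satisfies $|w|\leq c\eps$ pointwise, so the differential of $F$ is within $c\eps$ of the projection onto $\cN$. Thus $u$ is a $C^{2,\sigma}$ solution of a determined elliptic system with smooth coefficients, and it is smooth \cite{Morrey}. Hence $\Omega'=\Phi+d\eta(u)$ is a smooth harmonic $G$-structure. The path $\Omega+sw^\top+f(sw^\top)$, $0\leq s\leq1$, joins $\Omega$ to $\Omega'$.

\emph{Step 4: the metric.} Suppose that the metric of $\Omega'$ is Einstein. On a small ball, choose a coordinate function $\phi$ and a frame of $\Omega'$ in which $d\phi$ is proportional to $dx_0$. In this frame, $A\cdot\Omega'=d\phi\wedge b$ for a smooth $3$-form $b$, where $A$ is the generator of $B_\tau$. Let $\chi\not\equiv0$ be a cut-off function supported in the ball, and put $\zeta=N^{-1}\chi\sin(N\phi)\,b$.

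All other parameters are now fixed. By the implicit function theorem, for small $s$ there are smooth harmonic structures
\[\Omega_s=\Phi+s\,d\zeta+d\eta(u_s),\qquad u_0=u,\]
which depend differentiably on $s$ in the $C^2$ topology. The differential of $F$ at our solution annihilates $A\cdot\Omega'$. Its value on $d\zeta$ is therefore $O(N)$ in the Sobolev space $H^2$, and so $\dot u$ is $O(N)$ in $H^4$. Consequently the variation of the metric is
\[\chi\cos(N\phi)(A+A^t)+O(N)\quad\text{in }H^2.\]
The tensor $A+A^t$ is non-zero and traceless, and it annihilates $\nabla\phi$. So the variation of the traceless Ricci tensor is
\[\tfrac12N^2|d\phi|^2\chi\cos(N\phi)(A+A^t)+O(N)\quad\text{in }L^2.\]
This is non-zero for large $N$. For such an $N$ and small $s\neq0$, the metric of $\Omega_s$ is not Einstein.
\end{proof}

\section{Proof of the main theorem}
\label{sec:proofs}
In this section we deduce the results stated in Section~\ref{sec:statement}.

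\begin{proof}[Proof of Theorem~\ref{thm:main}]
Homotopic $G$-structures induce the same orientation, so the condition $\int_Ma^2>0$ is necessary. Conversely, let $\eps$ be the constant of Theorem~\ref{thm:perturbation}. Theorem~\ref{thm:approximate} gives a closed form in the class $a$ which is $\eps^3$-close to a smooth $G$-structure homotopic to $\Omega$. Theorem~\ref{thm:perturbation} turns it into a harmonic structure whose metric is not Einstein. Since quaternion-K\"ahler metrics are Einstein \cite{Salamon:Book}, this structure is not parallel.
\end{proof}

Corollary~\ref{cor:criterion} is an immediate consequence.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We use a standard fact: two oriented bundles of rank $8$ on a closed connected oriented $8$-manifold are isomorphic if they are stably isomorphic and have the same Euler number.

Embed a finite $2$-complex with the given fundamental group in $\R^9$. The boundary of a regular neighbourhood has the same fundamental group, is stably parallelizable, and has even Euler characteristic. Take its connected sum with copies of $S^4\times S^4$ and $S^3\times S^5$, using at least one of the former, so that the Euler characteristic becomes zero. The result is parallelizable and has $b_4^+>0$, so Corollary~\ref{cor:criterion} applies.

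A closed spin $7$-manifold $Y$ has an $\mathrm{SU}(2)$-structure \cite{FKMS}. Hence the structure group of $Y\times S^1$ reduces to $\Sp(1)\subset\Sp(2)\subset G$. The manifold $X=(S^4\times S^4)\#(S^3\times S^5)$ is stably parallelizable and has Euler characteristic $2$. So the tangent bundle of $(Y\times S^1)\#X$ is the pullback of that of $Y\times S^1$ under the collapsing map. This connected sum therefore has a $G$-structure. It also has $b_4^+>0$, and it contains $Y$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} is an existence $h$-principle. We do not prove a parametric or a relative version; the correction made in Section~\ref{sec:perturbation} is global. In particular, Corollary~\ref{cor:examples} does not prescribe the structure induced on the hypersurface. We do not know whether the germs produced by the embedding theorem of \cite{Conti} can always be realized inside closed manifolds.
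\end{remark}

\end{document}
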